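\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Heat kernel measures on $\mathrm{Diff}(S^1)$]{A Cameron--Martin Theorem for Heat Kernel Measures on the Diffeomorphism Group of the Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
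We consider Brownian motion on the diffeomorphism group of the circle for a right invariant Sobolev metric of any order $s>5/2$. Its heat kernel measure is shown to be equivalent to its left and right translates by $H^s$ diffeomorphisms, and singular to all of its other translates. We also show that the measure at time $T$ is absolutely continuous relative to the measure at time $T'$ if and only if $T\geq T'$. No curvature bound is used. Both results come from a theorem on compactness in total variation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction\label{s.1}}

\subsection{Basic setup}

Let $\T=\R/2\pi\mathbb{Z}$ carry its normalized Lebesgue measure, let $D=-i\partial$, and let $\la n\ra=(1+n^2)^{1/2}$. Throughout the paper
\[
s>5/2,\qquad \beta:=s-1,\qquad \alpha:=2s-3.
\]
Let $G$ be the group, under composition, of $C^1$ maps $g:\R\to\R$ with $g'>0$ and $g(x+2\pi)=g(x)+2\pi$. It is the universal cover of $\mathrm{Diff}^1_+(\T)$. For $1\le r\le\infty$ let $G^r$ be the subgroup of $C^r$ maps, and let
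\[
G_0:=\{h\in G:\ h-\id\in H^s(\T)\}.
\]
With the $H^s$ topology, $G_0$ is a topological group \cite{IKT}.

\begin{df}
An even sequence $a=(a_n)_{n\in\mathbb{Z}}$ is \textbf{admissible} if, for some $C<\infty$,
\begin{equation}
\la n\ra^{2s}a_n\geq C^{-1}\quad\text{and}\quad|\la n\ra^{2s}a_n-1|\leq C\la n\ra^{-1}\quad\text{for all }n.\label{e.adm}
\end{equation}
\end{df}

An admissible sequence defines a Hilbert norm $(\sum_n|\hat v(n)|^2/a_n)^{1/2}$ on $H^s(\T)$, and so a right invariant metric on $G_0$. The usual $H^s$ metric is the case $a_n=\la n\ra^{-2s}$. By a Brownian motion with \emph{spectrum} $a$ we mean a centered Gaussian field $W$ with $\E[W_t(x)W_r(y)]=(t\wedge r)\sum_na_ne^{in(x-y)}$. Brownian motion on $G$ is the stochastic flow
\begin{equation}
dg_t(x)=(dW_t)(g_t(x))\quad\text{with }g_0=\id.\label{e.flow}
\end{equation}
Because $W$ is stationary in $x$, the It\^o and Stratonovich forms of Eq.~(\ref{e.flow}) agree.

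\begin{nota}
The \textbf{heat kernel measure} is $\nu_T=\nu^a_T:=\Law(g_T)$. We write $\mu*\mu'$ for the law of $gg'$, where $g$ and $g'$ are independent with laws $\mu$ and $\mu'$. Equivalence of measures is denoted by $\sim$ and the total variation norm by $\|\cdot\|_{TV}$.
\end{nota}

The following facts may be found in Kunita \cite[Chapter 4]{Ku}. The process $g_t$ is continuous with values in $G^r$ for every $r<s-1/2$. The measures satisfy $\nu_T*\nu_{T'}=\nu_{T+T'}$, and each $\nu_T$ is invariant under $g\mapsto g^{-1}$.

\subsection{The main theorems}

\begin{thm}[Cameron--Martin theorem]\label{t.CM}
Let $a$ be admissible, $T>0$ and $h\in G$.
\begin{enumerate}
\item If $h\in G_0$, then $\delta_h*\nu_T$ and $\nu_T*\delta_h$ are both equivalent to $\nu_T$.
\item If $h\notin G_0$, then both are singular to $\nu_T$.
\end{enumerate}
\end{thm}

\begin{thm}[Comparison of heat kernel measures]\label{t.FH}
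Let $a,a'$ be admissible and $T,T'>0$. Then
\[
\nu^a_T\ll\nu^{a'}_{T'}\quad\text{if and only if}\quad T\geq T'.
\]
\end{thm}

Theorem \ref{t.CM} and the ``if'' half of Theorem \ref{t.FH} are proved in Section \ref{s.3}, assuming the compactness result in Theorem \ref{t.comp}. That result is proved in Sections \ref{s.4}--\ref{s.6}, and the ``only if'' half is proved in Section \ref{s.7}.

Quasi-invariance of heat kernel measures was established for loop groups by Driver \cite{Dr}. Driver and Gordina \cite[Theorems 7.2 and 7.3]{DG} derived it from an integrated Harnack inequality for projective and inductive limits of finite dimensional groups whose Ricci curvatures have a common lower bound. For nilpotent groups see \cite{DG2,Me,BGM}. That approach is not available for $G$. The Lie algebra of smooth vector fields on $\T$ has no nonzero finite dimensional quotient, and its transitive finite dimensional subalgebras have dimension at most three.

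The closest earlier work on the circle concerns the critical order $s=3/2$. There the Brownian motion of Malliavin \cite{Ma} (see also \cite{Fang}) lives on a group of homeomorphisms, and its quasi-invariance is the subject of Airault and Malliavin \cite{AM}. Quasi-invariant measures have also been built directly from Gaussian fields. These include the measures of Shavgulidze \cite{Sh} and of the Malliavins \cite{MM}, for translations on one side, and the SLE welding measures \cite{FS,BJ,Fan}, for translations on both sides. We know of no earlier quasi-invariance theorem for the measures $\nu_T$ considered here.

\begin{rems}\
\begin{enumerate}
\item Pickrell \cite[Conjecture 3.2]{Pi} conjectured that, on a Banach Lie group, quasi-invariance under $h$ requires $\mathrm{Ad}_h^*\mathrm{Ad}_h-I$ to be Hilbert--Schmidt. For $h\in G^\infty$ this operator has order zero and principal symbol $(h')^{-\alpha}-1$, so it is not even compact unless $h$ is a rotation. The criterion therefore does not extend to $G$, which is not a Banach Lie group.
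\item Both theorems descend to $\mathrm{Diff}^1_+(\T)$. Absolute continuity is preserved by the projection, item (2) of Theorem \ref{t.CM} applies to every lift of $h$, and the functional used in Section \ref{s.7} does not depend on the lift.
\item The condition $s>5/2$ makes the flow $C^2$. We prove nothing for $3/2<s\leq5/2$. Unlike \cite{DG}, we obtain no $L^p$ bounds on the densities for $p>1$.
\end{enumerate}
\end{rems}

\subsection{Examples and applications}

\begin{ex}
Replace $G$ by the additive group $C(\T)$ and $\nu_T$ by $\Law(W_T)$. Theorem \ref{t.CM} then becomes the classical Cameron--Martin theorem. However, the measures $\Law(W_T)$ are mutually singular for distinct $T$, and each is ergodic under translation by $H^s$. So Theorem \ref{t.FH} and the next two corollaries are all false in the flat case.
\end{ex}

\begin{cor}\label{c.cont}
The map $(T,h)\mapsto\nu_T*\delta_h$ is continuous in total variation on $(0,\infty)\times G_0$.
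\end{cor}

\begin{cor}\label{c.erg}
There is a measurable function $I:G\to(0,\infty)$, not $\nu_T$--a.e.\ constant, such that $I(hg)=I(gh)=I(g)$ for $\nu_T$--a.e.\ $g$ whenever $h\in G_0$. In particular the two sided action of $G_0$ on $(G,\nu_T)$ is not ergodic.
\end{cor}

Here is an informal account of the mechanism. Near a point $x$, the high frequency part of $\ln g_T'$ is nearly Gaussian, with variance proportional to
\[
A_T(x):=\int_0^Tg_t'(x)^\alpha\,dt.
\]
Thus $g_T$ determines $A_T$. One might expect the high frequencies of $A_T$ to reveal further functionals of the path, and so on without end. They do not, because the joint high frequency covariance of $(\ln g'_T,\ln A_T)$ is proportional to
\begin{equation}
\int_0^Tm_rm_r^{\mathrm{tr}}\,dA_r=A_T\Sigma,\quad\text{where }
m_r:=\begin{pmatrix}1\\ \alpha(1-A_r/A_T)\end{pmatrix},\ \
\Sigma:=\begin{pmatrix}1&\alpha/2\\ \alpha/2&\alpha^2/3\end{pmatrix}.\label{e.key}
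\end{equation}
This depends on the path only through $A_T$. Consequently the Fourier partial sums of the pair, taken at dyadic scales, are close to a Markov chain whose transition kernels are the same for a large class of flows.

\section{Controlled flows\label{s.2}}

Fix $\tau>0$ and an admissible sequence $a^\circ$. We will perturb the flow on an initial time interval, and then let it run freely, with spectrum $a^\circ$, for time $\tau$.

\begin{df}
A \textbf{control} is a quadruple $\cc=(t_0,a,\kappa,h)$, where $t_0>0$, $a$ is admissible, $\kappa:[0,t_0]\to G^\infty$ is continuous with $\kappa_0=\id$, and $h\in G_0$. A family of controls is \textbf{bounded} if $t_0$ and the constant in Eq.~(\ref{e.adm}) are bounded, all $\kappa_t$ lie in one compact subset of $G^\infty$, and all $h$ lie in one compact subset of $G_0$.
\end{df}

Given $\cc$, put $T=t_0+\tau$ and $\kappa_t=\kappa_{t_0}$ for $t\in[t_0,T]$. Let $W$ have independent increments, with spectrum $a$ on $[0,t_0]$ and $a^\circ$ on $[t_0,T]$. Let $\omega_t$ be the sum of the spectrum in force at time $t$. Write $\kappa^*v=(v\circ\kappa)/\kappa'$ and $b_t=-\kappa_t''/(2\kappa_t'^3)$, and let $\theta$ be the flow
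\begin{equation}
d\theta_t=(\kappa_t^*dW_t)(\theta_t)+\omega_tb_t(\theta_t)\,dt\quad\text{with }\theta_0=\id.\label{e.theta}
\end{equation}
The \emph{characteristics} of $\theta$ are its drift and the covariance kernel, per unit time, of its driving noise. Finally set
\[
\varphi_t:=\kappa_t\theta_th\quad\text{and}\quad\Lambda(\cc):=\Law(\varphi_T).
\]
By It\^o's formula, $d\varphi_t=(dW_t)(\varphi_t)$ on any interval where $\kappa$ is constant. Hence
\[
\Lambda(\cc)=\nu_\tau^{a^\circ}*\Law(\varphi_{t_0})\quad\text{and}\quad
\Lambda(t_0,a,\id,h)=\nu^{a^\circ}_\tau*\nu^a_{t_0}*\delta_h.
\]

\begin{thm}[Compactness]\label{t.comp}
As $\cc$ ranges over a bounded family, the measures $\Lambda(\cc)$ form a relatively compact set for the total variation norm.
\end{thm}

We assume this theorem until the end of Section \ref{s.3}.

\begin{cor}\label{c.conv}
Let $\cc_n$ be a bounded sequence of controls.
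\begin{enumerate}
\item Suppose the finite dimensional distributions of $\Lambda(\cc_n)$ converge weakly to those of a probability measure $\mu$ on $G$. Then $\|\Lambda(\cc_n)-\mu\|_{TV}\to0$.
\item Suppose $\cc_n=(t_0,a^n,\kappa^n,\id)$ and $\kappa^n_{t_0}\to k$ in $G^\infty$. Suppose also that, for each $t\le t_0$, the integrals over $[0,t]$ of the characteristics converge pointwise to those of a Brownian flow $\bar\theta$. Then item (1) applies with $\mu=\nu_\tau^{a^\circ}*\Law(k\bar\theta_{t_0})$.
\end{enumerate}
\end{cor}

\begin{proof}
In item (1), every total variation limit point must equal $\mu$. In item (2), the motion of finitely many points under Eq.~(\ref{e.theta}) is a diffusion whose covariance and drift are bounded in $C^2$, uniformly in $n$ and $t$. The laws of these diffusions are tight. Freezing the position on short time intervals shows that every limit solves the martingale problem for the corresponding motion under $\bar\theta$, and this problem is well posed; see \cite[Chapters 5 and 11]{SV}.
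\end{proof}

Corollary \ref{c.cont} is immediate from item (1). Below we repeatedly use that the measures absolutely continuous relative to a given measure form a closed set in total variation.

\begin{prop}\label{p.kappa}
For every $\kappa$ we have $\Lambda(t_0,a,\kappa,\id)\sim\nu_\tau^{a^\circ}*\nu^a_{t_0}$.
\end{prop}

\begin{proof}
Abbreviate the left side to $\Lambda[\kappa]$. Let $\gamma:[0,t_0]\to G^\infty$ be continuous and piecewise linear in $t$, with $\gamma_0=\id$. Shift $W$ by $\int_0^{t\wedge t_0}u_r\,dr$, where $\kappa_r^*u_r=\dot\gamma_r\circ\gamma_r^{-1}$. This is a Cameron--Martin shift, and it adds the drift $\dot\gamma_t\circ\gamma_t^{-1}$ to Eq.~(\ref{e.theta}). By It\^o's formula, $\gamma_t^{-1}\theta_t$ then solves Eq.~(\ref{e.theta}) with $\kappa_t\gamma_t$ in place of $\kappa_t$. Therefore $\Lambda[\kappa\gamma]\sim\Lambda[\kappa]$.

Given a second path $\tilde\kappa$, let $\gamma^n$ be piecewise linear interpolations of $t\mapsto\kappa_t^{-1}\tilde\kappa_t$ with mesh tending to zero. They take values in $G^\infty$, which is convex. By Corollary \ref{c.conv}, $\Lambda[\kappa\gamma^n]\to\Lambda[\tilde\kappa]$, so $\Lambda[\tilde\kappa]\ll\Lambda[\kappa]$. Both paths were arbitrary, and the result follows.
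\end{proof}

\section{Proof of Theorem \ref{t.CM} and of sufficiency in Theorem \ref{t.FH}\label{s.3}}

For $g\in G$ define the periodic function $f_g:=\ln g'+g-\id$. Then
\begin{equation}
f_{gh}=f_g\circ h+f_h\quad\text{and}\quad e^{g(x)}=\int_{-\infty}^xe^{f_g(y)+y}\,dy.\label{e.f}
\end{equation}
In particular $g\mapsto f_g$ is injective.

\begin{proof}[Proof of Theorem \ref{t.CM}]
By inversion invariance it suffices to treat right translations.

(1) Take $a^\circ=a$ and $t_0=\tau=T/2$. For $h\in G^\infty$ let $\kappa^n_t=\id+(nt\wedge1)(h-\id)$. For $t\geq1/n$, the characteristics in Eq.~(\ref{e.theta}) are those of $h^{-1}g_th$. So Corollary \ref{c.conv} gives $\Lambda(t_0,a,\kappa^n,\id)\to\nu_T*\delta_h$, and Proposition \ref{p.kappa} gives $\nu_T*\delta_h\ll\nu_T$. By Corollary \ref{c.cont} and the density of $G^\infty$, this holds for all $h\in G_0$. Applying it also to $h^{-1}$ proves equivalence.

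(2) Choose $r\in(\beta,s-1/2)$. If $h\notin G^r$, then $\nu_T$ and $\nu_T*\delta_h$ are carried by the disjoint sets $G^r$ and $G^rh$. Suppose $h\in G^r\setminus G_0$. Then $h-\id\in H^\beta$ and $\ln h'\notin H^\beta$, so $f_h\notin H^\beta$. Hence there are real trigonometric polynomials $u_n$ with $\la f_h,u_n\ra=1$ and $\|u_n\|_{H^{-\beta}}\to0$. With $V=(1+\partial)W$ and $k\in\{\id,h\}$, It\^o's formula gives
\[
f_{g_Tk}=f_k+\int_0^T(dV_t)\circ(g_tk)-\frac T2\sum_nn^2a_n.
\]
The spectrum of $V$ is $O(\la n\ra^{-2\beta})$. Since $r>\beta$, composition with $g_tk$ is bounded on $H^\beta$, almost surely uniformly in $t\leq T$. So the pairing of the stochastic integral with $u_n$ has quadratic variation $O(\|u_n\|^2_{H^{-\beta}})$ almost surely. It follows that $\la f_g,u_n\ra$ tends to $0$ in $\nu_T$--measure and to $1$ in $\nu_T*\delta_h$--measure. The two measures are therefore singular.
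\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{t.FH}]
\emph{Step 1: changing the spectrum.} Suppose first that $a'\leq a$, with equality for all but finitely many $n$. On $[0,t_0]$ write the noise as $W^-+W^+$, with independent terms of spectra $a'$ and $a-a'$. The flow $\kappa$ of $W^+$ is a continuous path in $G^\infty$. Let $\theta$ solve Eq.~(\ref{e.theta}) with this $\kappa$ and with the noise $W^-$. By the It\^o--Wentzell formula, $\kappa_t\theta_t$ is the flow of $W^-+W^+$; this is the usual decomposition of a flow, as in \cite{Ku}. Conditioning on $\kappa$ gives $\nu_\tau^{a^\circ}*\nu^a_{t_0}=\E\,\Lambda(t_0,a',\kappa,\id)$. Hence, by Proposition \ref{p.kappa},
\begin{equation}
\nu_\tau^{a^\circ}*\nu^a_{t_0}\sim\nu_\tau^{a^\circ}*\nu^{a'}_{t_0}.\label{e.aa}
\end{equation}
Passing through $\min(a,a')$ proves Eq.~(\ref{e.aa}) whenever $a$ and $a'$ differ in finitely many places. In general, apply Corollary \ref{c.conv} to the spectra which equal $a'$ on $[-n,n]$ and $a$ elsewhere. This shows that the right side of Eq.~(\ref{e.aa}) is absolutely continuous relative to the left side. By symmetry Eq.~(\ref{e.aa}) always holds. By inversion it also holds with the order of the factors reversed. Thus
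\begin{equation}
\nu_T^a=\nu^a_{T/2}*\nu^a_{T/2}\sim\nu^a_{T/2}*\nu^{a'}_{T/2}\sim\nu^{a'}_{T/2}*\nu^{a'}_{T/2}=\nu^{a'}_T.\label{e.aa2}
\end{equation}

\emph{Step 2: increasing the time.} Take $a^\circ=a$, $t_0=\tau=T'/2$ and $k\in G^\infty$. Let $\kappa^n_t(x)=k(x+nt)-nt$ for $1/n\leq t\leq t_0-1/n$, and interpolate linearly to $\id$ at $t=0$ and $t=t_0$. The limiting characteristics are the averages over rotations of those for $\kappa\equiv k$. The averaged drift is zero, because $k''/k'^3$ is the derivative of a periodic function. The averaged covariance is stationary, with the positive spectrum
\[
\bar a_n=\E\big|\widehat{k^*W_1}(n)\big|^2=\sum_la_l|\hat u_n(l)|^2,\quad\text{where }u_n=(e^{in\,\cdot}/k'^2)\circ k^{-1}.
\]
Here $W_1$ has spectrum $a$. The standard expansion of a pseudodifferential operator on an oscillating function \cite[Section 18.1]{Ho} gives, for real $p$,
\[
\la D\ra^{-p}u_n=|n(k^{-1})'|^{-p}u_n+O(|n|^{-p-1})\quad\text{uniformly on }\T.
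\]
Taking $p=2s$ and $p=2s+1$, and using Eq.~(\ref{e.adm}), we find
\[
\bar a_n=|n|^{-2s}\big(\lambda+O(|n|^{-1})\big),\quad\text{where }\lambda=\int_\T(k')^\alpha.
\]
So $\bar a/\lambda$ is admissible, and the limiting flow has law $\nu^{\bar a/\lambda}_{\lambda t_0}$ at time $t_0$. By Eq.~(\ref{e.aa2}), Corollary \ref{c.conv} and Proposition \ref{p.kappa},
\[
\nu^a_{\tau+\lambda t_0}\sim\nu^a_\tau*\nu_{\lambda t_0}^{\bar a/\lambda}\ll\nu^a_{T'}.
\]
Since $\alpha>1$, the number $\lambda$ takes every value in $[1,\infty)$ as $k$ varies. Another use of Eq.~(\ref{e.aa2}) finishes the proof.
\end{proof}

\section{A conditionally Gaussian approximation\label{s.4}}

In Sections \ref{s.4}--\ref{s.6} we fix a bounded family of controls, and all constants are uniform over this family. We will condition on most of the noise and linearize in the rest. In finite dimensions, approximations of this kind were used to produce densities by Fournier and Printems \cite{FP} and by Debussche and Romito \cite{DR}. Here the dimension grows with the accuracy of the approximation.

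\begin{nota}
Fix $0<\varepsilon<\min(\beta-3/2,1/2)$, and let $\eta>0$ be sufficiently small in terms of $s$ and $\varepsilon$. For a sufficiently large integer $j$ put
\[
M=2^j\quad\text{and}\quad N=M^{1-\eta}.
\]
We write $X\lesssim Y$ if $X\leq CY$ with $C$ independent of $j$. We write $X\lessapprox Y$ if $X\lesssim M^{c\eta}Y$ with $c$ depending only on $s$. Thus $M/N\lessapprox1$, and $j^p\lessapprox1$ for every fixed $p$. Let $E_j\subset L^2(\T;\R^2)$ be the trigonometric polynomials of degree at most $M$, and let $P_j$ be the orthogonal projection onto $E_j$.
\end{nota}

\subsection{The extended endpoint}

For a continuous path $\psi:[0,T]\to G^2$ let
\[
A_t[\psi]=\int_0^t(\psi_r')^\alpha dr,\qquad F[\psi]=\big(f_{\psi_T},\ln A_T[\psi]\big),
\]
and $\|\psi\|_*=\sup_t(\|\psi_t-\id\|_{C^2}+\|1/\psi_t'\|_\infty)$. By Eq.~(\ref{e.f}),
\begin{equation}
F[\psi h]=F[\psi]\circ h+c_h,\quad\text{where }c_h:=(f_h,\alpha\ln h').\label{e.coc}
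\end{equation}
Let $J=(1+\partial)^{-1}$, $U_rv=v\circ\psi_r$ and $w_t=\ln\psi_t'$. For $v\in L^2(\T)$ put $z=(U_rJv)/\psi_r'$. The derivative of $F$ at $\psi$ in the direction $t\mapsto1_{t\geq r}\psi_t'z$ is
\begin{equation}
B_r[\psi]v:=\Big(z'+(w_T'+\psi_T')z,\ \frac\alpha{A_T}\int_r^T(z'+w_t'z)\,dA_t\Big).\label{e.B}
\end{equation}
Since $z'=U_rv-(\psi_r'+w_r')z$, we may write
\begin{equation}
B_r=B_r^0+B_r^1,\quad\text{where }B_r^0=m_rU_r\ \text{ and }\ B_r^1=\ell_rU_rJ.\label{e.B01}
\end{equation}
Here $m_r$ is as in Eq.~(\ref{e.key}), an identity which holds for any path $\psi$, and
\[
\ell_r=\frac1{\psi_r'}\Big(w_T'+\psi_T'-w_r'-\psi_r',\ \frac\alpha{A_T}\int_r^T(w_t'-w_r'-\psi_r')\,dA_t\Big).
\]

\subsection{Splitting the noise}

Fix a smooth, even, positive function $\sigma$ on $\R$ such that $\xi^{2\beta}\sigma(\xi)$ is non-decreasing for $\xi\geq0$ and equals $1$ for $\xi\geq1$. Put $q_n=\la n\ra^2a_n$, with $a^\circ$ in place of $a$ after time $t_0$. Define
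\[
q^j_n=\min\{q_n,N^{-2\beta}\sigma(n/N)\}\ \text{ if }|n|<N,\qquad q_n^j=q_n\ \text{ if }|n|\geq N.
\]
These numbers decrease with $j$, and Eq.~(\ref{e.adm}) implies
\begin{equation}
q_n^j\asymp\max(N,|n|)^{-2\beta}\quad\text{and}\quad|q_n^j-N^{-2\beta}\sigma(n/N)|\lesssim N^{-2\beta-1}.\label{e.q}
\end{equation}
For the second estimate, note that the minimum can equal $q_n$ only if $|n|\gtrsim N$.

We realize $W$ as a sum of independent Brownian motions, so that $W=W^j+\rho^j$ for each $j$ with the following properties. The term $\rho^j$ is independent of $\mathcal G_j:=\sigma(W^i:i\leq j)$, and $V^j:=(1+\partial)\rho^j$ has spectrum $q^j$. Then $W^j$ has only frequencies $|n|<N$.

Let $\theta^j$ solve Eq.~(\ref{e.theta}) with $W^j$, and the sum $\omega^j$ of its spectrum, in place of $W$ and $\omega$. Let $h_j-\id$ be the Fourier truncation of $h-\id$ to $|n|\leq N$. Then $h_j\in G^\infty$ for large $j$, and
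\begin{equation}
\|h-h_j\|_{C^i}\lesssim N^{i+1/2-s}\ \ (i\leq2),\qquad\|h_j^{(i)}\|_\infty\lesssim N^{i-1}\ \ (i\geq1).\label{e.h}
\end{equation}
Define
\[
\chi_t=\chi^j_t:=\kappa_t\theta_t^jh_j,\qquad L^j:=\int_0^TB_r[\chi]\,dV_r^j,\qquad Y_j:=F[\chi]+c_h-c_{h_j}+L^j.
\]
Conditionally on $\mathcal G_j$, the vector $L^j$ is centered Gaussian with covariance
\begin{equation}
\mathcal C=\int_0^TB_r[\chi]\,Q_r\,B_r[\chi]^*\,dr,\label{e.C}
\end{equation}
where $Q_r$ is the Fourier multiplier $q^j$ in force at time $r$.

\begin{lem}\label{l.flow}
For every $p<\infty$ and every integer $d\geq1$:
\begin{enumerate}
\item $\E\|\varphi\|_*^p+\E\|\chi\|_*^p\lesssim1$ and $\E\sup_t\|\chi_t-\id\|^p_{C^d}\lesssim N^{dp}$;
\item $\E\|F[\varphi]-Y_j\|_2^2\lesssim N^{-2\beta-2\varepsilon}$;
\item almost surely, $\sup_t\|\theta^j_t-\theta_t\|_{C^2}\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\vartheta=\theta^j$, $dX=\kappa^*dW^j$ and $dZ=\kappa^*d\rho^j$. Let $|X|_i^2$ be the supremum over $t$ and $x$ of the variance rate of $\partial^iX$, and similarly for $Z$. Summing the spectra gives
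\begin{gather*}
|X|_i\lesssim N^{\max(i-2,0)},\qquad|\omega-\omega^j|\lesssim N^{-2\beta},\\
|Z|_0\lesssim N^{-\beta},\qquad|Z|_1\lesssim N^{1/2-\beta},\qquad|Z|_2\lesssim N^{3/2-\beta}.
\end{gather*}
Since $\sum_n\la n\ra^{4+2\varepsilon'}a_n\lesssim1$ for some $\varepsilon'>\varepsilon$, the standard moment estimates for flows \cite[Section 4.6]{Ku} apply uniformly. They bound all moments of $\sup_t\|\theta_t-\id\|_{C^{2+\varepsilon}}$ and of $\sup_t\|1/\theta_t'\|_\infty$, and likewise for $\vartheta$. This proves the first assertion of (1).

Call a random variable $O(R)$ if each of its $L^p$ norms is $\lesssim R$, uniformly in $t$ and $x$. Call a stochastic differential $O(R)$ if its drift rate and the square root of its variance rate are $O(R)$. The differential $d\Xi=dX'(\vartheta)+\omega^jb'(\vartheta)dt$ has bounded rates. So the Burkholder--Davis--Gundy and Gronwall inequalities show that
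\begin{equation}
du=u\,d\Xi+O(R)\text{ and }u_0=0\quad\Longrightarrow\quad\sup\nolimits_t|u_t|=O(R).\label{e.gron}
\end{equation}
Differentiating the equation for $\vartheta$ and using induction gives $\sup_t|\partial^i\vartheta_t|=O(N^{i-1})$ for $i\geq1$. By the chain rule and Eq.~(\ref{e.h}), the same holds for $\chi$. The embedding $H^{d+1}\subset C^d$ completes (1).

Let $\delta=\theta-\vartheta$. Its differential consists of terms with rates bounded by $C|\delta|$ and terms which are $O(N^{-\beta})$. Hence $\sup_t|\delta_t|=O(N^{-\beta})$. Interpolation with the $C^{2+\varepsilon}$ bound and the Borel--Cantelli lemma prove (3).

For (2), let $\zeta_t=\vartheta_t'\int_0^t(dZ_r)(\vartheta_r)/\vartheta_r'$. Since $X$ and $Z$ are independent,
\[
d\zeta=\zeta\,d\Xi+dZ(\vartheta),\qquad
d\zeta'=\zeta'd\Xi+\zeta\vartheta'\big(dX''(\vartheta)+\omega^jb''(\vartheta)dt\big)+\vartheta'dZ'(\vartheta).
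\]
Taylor's formula gives
\[
d\delta'=\delta'd\Xi+O(N^{1/2-\beta})\quad\text{and}\quad d(\delta-\zeta)=(\delta-\zeta)d\Xi+O(N^{1/2-2\beta}).
\]
By Eq.~(\ref{e.gron}), $\delta'=O(N^{1/2-\beta})$ and $\delta-\zeta=O(N^{1/2-2\beta})$. The martingale part of $d(\delta'-\zeta')-(\delta'-\zeta')d\Xi$ is
\begin{align*}
&\delta'\big[dX'(\theta)-dX'(\vartheta)\big]+\vartheta'\big[dX'(\theta)-dX'(\vartheta)-\delta\,dX''(\vartheta)\big]\\
&\quad+\vartheta'(\delta-\zeta)\,dX''(\vartheta)+\delta'dZ'(\theta)+\vartheta'\big[dZ'(\theta)-dZ'(\vartheta)\big].
\end{align*}
These five terms are $O(N^{c-2\beta})$ with $c=\frac12,1,\frac12,1,\frac32$ respectively. The drift consists of the analogues of the first three terms and a term $O(N^{-2\beta})$. Hence $\delta'-\zeta'=O(N^{3/2-2\beta})$.

Suppose first that $h=\id$. Expand $F[\kappa\theta]$ about $\vartheta$. The quadratic remainder is $O(N^{1-2\beta})$, and replacing $\delta$ by $\zeta$ in the linear term costs $O(N^{3/2-2\beta})$. What remains is the derivative of $F$ at $\chi$ in the direction
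\[
\kappa_t'(\vartheta_t)\zeta_t=\chi_t'\int_0^t(d\rho^j_r)(\chi_r)/\chi_r'.
\]
By the stochastic Fubini theorem this derivative is $L^j$. Thus $F[\varphi]-Y_j=O(N^{-\beta-\varepsilon})$ at each point.

For general $h$, let $F^\circ$ and $Y_j^\circ$ be the objects obtained with $h=\id$. Eq.~(\ref{e.coc}) gives $F[\varphi]-Y_j=F^\circ\circ h-Y_j^\circ\circ h_j$. By Eq.~(\ref{e.h}), $\|F^\circ\circ h-F^\circ\circ h_j\|_\infty\lesssim\|F^\circ\|_{C^1}N^{-\beta-1/2}$, and (2) follows.
\end{proof}

\section{Covariance estimates\label{s.5}}

For a continuous path $\psi$ in $G^2$, let $\lambda[\psi]$ be the bottom of the spectrum of $\mathcal M[\psi]:=\int_0^TB_rB_r^*\,dr$ on $L^2(\T;\R^2)$. Here $[0,T]$ stands for the time interval of $\psi$.

\begin{lem}[Non-degeneracy]\label{l.nd}
The function $\lambda$ is continuous for uniform $C^2$ convergence of paths. Moreover $\lambda[\psi]>0$ unless $\psi_t'$ is independent of $t$.
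\end{lem}

\begin{proof}
The operator $\int_0^TB_r^0B_r^{0*}dr$ is multiplication by $\int_0^Tm_rm_r^{\mathrm{tr}}/\psi_r'\,dr$. It is norm continuous in $\psi$, and it is strictly positive by Eq.~(\ref{e.key}), since $\det\Sigma=\alpha^2/12$. Next, $J$ is compact and $U_r$ is strongly continuous in $(r,\psi)$. So $B_r^0B_r^{1*}$, its adjoint, and $B_r^1B_r^{1*}$ are compact and norm continuous in $(r,\psi)$. Hence $\mathcal M$ is norm continuous, and $0$ is not in its essential spectrum. It remains to examine its kernel.

Suppose $\mathcal Mu=0$ with $u=(u_1,u_2)$. By continuity, $B_r^*u=0$ for every $r$. For each $r$, the map $v\mapsto z$ is a bijection from $L^2$ to $H^1$. So $u$ is orthogonal to the right side of Eq.~(\ref{e.B}) for every $r$ and every $z\in H^1$. The operator $z\mapsto z'+(w_T'+\psi_T')z$ maps $H^1$ onto $L^2$, because its coefficient has mean $1$. Taking $r=T$ therefore gives $u_1=0$. Differentiating in $r$ with $z$ fixed now gives
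\[
\big\la(\psi_t')^{\alpha-1}u_2/A_T,\ (\psi_t'z)'\big\ra=0\quad\text{for all }t\text{ and }z.
\]
Thus $(\psi_t')^{\alpha-1}u_2/A_T$ is constant on $\T$ for each $t$. If $u_2\neq0$, then since $\alpha\neq1$, the ratio $\psi_t'/\psi_0'$ is constant on $\T$. The constant is $1$, as both functions have mean $1$.
\end{proof}

For $t\geq t_0$ write $\chi_t=\hat\chi_{t-t_0}\chi_{t_0}$. Then $\hat\chi=\hat\chi^j$ is a path on $[0,\tau]$, and the joint law of $(\hat\chi^j)_j$ does not depend on the control. Fix an integer $d\geq(\beta+4)/\eta$ and define the event
\[
\Omega_j:=\Big\{\|\chi\|_*\leq j,\ \ \sup_t\|\chi_t-\id\|_{C^{d+2}}\leq jN^{d+2},\ \ \lambda[\hat\chi]\geq1/j\Big\}\in\mathcal G_j.
\]
By Lemma \ref{l.flow}(3), $\hat\chi^j$ converges almost surely to the flow $\hat g$ with spectrum $a^\circ$. The process $\ln\hat g_t'(0)$ is a Brownian motion with drift, so $\lambda[\hat g]>0$ almost surely. Together with Lemma \ref{l.flow}(1) and Chebyshev's inequality, this shows that
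\begin{equation}
\delta_i:=\sup_\cc\PP\Big(\bigcup_{j\geq i}\Omega_j^c\Big)\to0\quad\text{as }i\to\infty.\label{e.good}
\end{equation}

Let $u$ be any of $F[\chi]$, $\ell_r$ or $c_{h_j}$. On $\Omega_j$, interpolation between the $C^2$ and $C^{d+2}$ bounds gives $\|u\|_{C^d}\lessapprox N^{d+2}$. By the choice of $d$,
\begin{equation}
\sum_{|n|>M/4}|\hat u(n)|\lessapprox N^{d+2}M^{1/2-d}\leq M^{-\beta-1}.\label{e.tail}
\end{equation}

\begin{prop}\label{p.cov}
Let $A=A_T[\chi]$. On $\Omega_j$:
\begin{enumerate}
\item $\|\mathcal C\|_{op}\lessapprox M^{-2\beta}$;
\item $\la\mathcal Cu,u\ra\gtrapprox M^{-2\beta}\|u\|_2^2$ for $u\in E_{j+1}$;
\item $\|\mathcal Cu-A\Sigma|D|^{-2\beta}u\|_2\lessapprox M^{-2\beta-1}\|u\|_2$ whenever $P_{j-1}u=0$.
\end{enumerate}
\end{prop}

\begin{proof}
On $\Omega_j$ the operators $U_r$, $U_r^*$ and multiplication by $m_r$ have norms $\lessapprox1$ on $L^2$ and on $H^1$. By duality the same is true on $H^{-1}$. Also $\|\ell_r\|_\infty\lessapprox1$. Item (1) now follows from Eqs.~(\ref{e.q}) and (\ref{e.C}). For the other two items assume $\|u\|_2=1$.

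(2) For $r\geq t_0$, the definition of $B_r$ as a derivative and Eq.~(\ref{e.coc}) give
\[
B_r[\chi]v=\begin{pmatrix}1&0\\0&1-A_{t_0}/A\end{pmatrix}\big(B_{r-t_0}[\hat\chi]v\big)\circ\chi_{t_0}.
\]
Since $1-A_{t_0}/A\gtrapprox1$ and $\lambda[\hat\chi]\geq1/j$, we get $\int_0^T\|B_r^*u\|_2^2\,dr\gtrapprox1$. On the other hand $\|B_r^*u\|_{H^1}\lessapprox M$ by Eq.~(\ref{e.B01}). So there is $M'$, with $M\leq M'\lessapprox M$, such that the frequencies $|n|\leq M'$ carry at least half of this integral. On those frequencies $q_n^j\gtrsim(M')^{-2\beta}$, which proves (2).

(3) We have $\|u\|_{H^{-1}}\lesssim M^{-1}$, and so $\|JB_r^{0*}u\|_2\lessapprox M^{-1}$. Split $\ell_r$ at frequency $M/4$. The product of the low part with $u$ has only frequencies above $M/4$, and the high part is bounded by Eq.~(\ref{e.tail}). Hence $\|\ell_r\cdot u\|_{H^{-1}}\lessapprox M^{-1}$ and $\|B_r^{1*}u\|_2\lessapprox M^{-1}$. Since $J$ commutes with $Q_r$, all terms of $\mathcal Cu$ containing $B_r^1$ are within the allowed error. By Eq.~(\ref{e.q}) we may also replace $Q_r$ by $N^{-2\beta}\sigma(D/N)$.

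The last operator is convolution over $\R$ with $\varrho_N(x)=N^{1-2\beta}\varrho(Nx)$, where $\varrho$ has Fourier transform $\sigma$. As $2\beta>2$, both $\varrho$ and $\varrho'$ are bounded and rapidly decreasing. We are left with the integral over $r$ of
\[
\int_\R m_r(x)\,\varrho_N\big(\chi_r(x)-\chi_r(y)\big)\,m_r(y)^{\mathrm{tr}}u(y)\,dy.
\]
Replace $m_r(y)$ by $m_r(x)$, and $\chi_r(x)-\chi_r(y)$ by $\chi_r'(x)(x-y)$. The change in the kernel is
\[
\lessapprox N^{1-2\beta}\big(|x-y|+N|x-y|^2\big)\big(1+N|x-y|/j\big)^{-4}.
\]
By Young's inequality the operator changes by $\lessapprox N^{-2\beta-1}$ in norm. The new operator multiplies $\hat u(n)e^{inx}$ by
\[
m_rm_r^{\mathrm{tr}}(\chi_r')^{-1}N^{-2\beta}\sigma\big(n/(N\chi_r')\big)=m_rm_r^{\mathrm{tr}}(\chi_r')^\alpha|n|^{-2\beta}.
\]
Here we used $\alpha=2\beta-1$ and $|n|>M/2\geq N\chi_r'$, which holds for large $j$. Integrating in $r$ and applying Eq.~(\ref{e.key}) proves (3).
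\end{proof}

\section{Proof of Theorem \ref{t.comp}\label{s.6}}

\subsection{A Markov chain in the frequency variable}

Put $\Delta=P_{j+1}-P_j$, $\Pi=\Pi_j=P_{j+1}-P_{j-1}$ and $D_0=(M/|D|)^\beta\Pi$. For $u\in C(\T;\R)$ define the operator
\[
R(u):=D_0\,e^u\Sigma\,D_0+P_{j-1}\quad\text{on }E_{j+1}.
\]
It is symmetric, with spectrum between $C^{-1}e^{-\|u\|_\infty}$ and $Ce^{\|u\|_\infty}$.

Consider a Gaussian vector in $E_{j+1}$ with mean $P_{j+1}c$ and covariance $M^{-2\beta}K$, where $K>0$. Given that its $P_j$ component is $y$, its $\Delta$ component is Gaussian with
\begin{equation}
\text{mean }\ \Delta c-S_K^{-1}\Delta K^{-1}(y-P_jc)\quad\text{and covariance }\ M^{-2\beta}S_K^{-1}.\label{e.cond}
\end{equation}
Here $S_K=\Delta K^{-1}\Delta$, acting on the range of $\Delta$.

\begin{df}
For $c\in L^2(\T;\R^2)$ and $y=(y_1,y_2)\in E_j$, let $\Gamma_j^c(y,\cdot)$ be the law on $E_{j+1}$ of $y+y'$, where $y'$ has the Gaussian law (\ref{e.cond}) with $K=R(y_2)$.
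\end{df}

Since $\Delta R(u)^{-1}P_{j-1}=0$, the kernel $\Gamma_j^c$ depends on $c$ only through $\Pi c$. The kernels $\Gamma_j^0$ do not depend on the control at all.

\begin{lem}\label{l.inv}
Let $K=M^{2\beta}P_{j+1}\mathcal CP_{j+1}$ on $E_{j+1}$, and let $R=R(\ln A)$. On $\Omega_j$ the operators $K^{\pm1}$ and $R^{\pm1}$ have norms $\lessapprox1$, and $\|\Delta(K^{-1}-R^{-1})\|_{op}\lessapprox M^{-1}$.
\end{lem}

\begin{proof}
The first assertion follows from Proposition \ref{p.cov} and $A^{\pm1}\lessapprox1$. Write $\approx$ for equality up to an operator of norm $\lessapprox M^{-1}$. Choose even functions $\Theta_1,\Theta_2\in C_c^\infty(\R)$ with $\Theta_1=0$ on $[0,\frac12]$, $\Theta_1=1$ on $[1,2]$, and $\Theta_2(\xi)=\xi^{-\beta}$ on $[\frac12,2]$. We also write $\Theta_i$ for $\Theta_i(D/M)$. Since $\|A'\|_\infty\lessapprox1$, Young's inequality applied to the kernel of the commutator gives $[\Theta_i,A]\approx0$. It follows that $[\Theta_1,R]\approx0$ and $[\Theta_1,R^{-1}]\approx0$.

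On $E_{j+1}$ we have $R\Theta_1=\Pi\Theta_2A\Sigma\Theta_2\Theta_1$. Proposition \ref{p.cov}(3) gives $K\Theta_1\approx P_{j+1}A\Sigma\Theta_2^2\Theta_1$. Commute the multipliers to the left and use $\Pi\Theta_1=P_{j+1}\Theta_1$. This shows that $(R-K)\Theta_1\approx0$. Since $\Delta=\Theta_1\Delta$,
\[
(K^{-1}-R^{-1})\Delta=K^{-1}(R-K)R^{-1}\Theta_1\Delta\approx K^{-1}(R-K)\Theta_1R^{-1}\Delta\approx0.
\]
Now take adjoints.
\end{proof}

For an event $\Omega'$, let $\Law(Y;\Omega')$ denote the measure $\PP(\{Y\in\cdot\}\cap\Omega')$.

\begin{prop}\label{p.step}
Let $\Omega'\in\mathcal G_j$ with $\Omega'\subset\Omega_j$, and let $\Omega''=\Omega'\cap\Omega_{j+1}$. Then
\[
\big\|\Law(P_{j+1}Y_{j+1};\Omega'')-\Law(P_jY_j;\Omega')\Gamma_j^{c_h}\big\|_{TV}\leq\PP(\Omega'\setminus\Omega'')+CM^{-\eta}.
\]
\end{prop}

\begin{proof}
\emph{Step 1.} Condition on $\mathcal G_{j+1}$. Then $P_{j+1}Y_j$ and $P_{j+1}Y_{j+1}$ are jointly Gaussian, since both are affine in $V^{j+1}$. On $\Omega_{j+1}$ the covariance of the second is $\gtrapprox M^{-2\beta}$ by Proposition \ref{p.cov}(2). Lemma \ref{l.A}(2) and Lemma \ref{l.flow}(2) then give
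\begin{equation}
\|\Law(P_{j+1}Y_{j+1};\Omega'')-\Law(P_{j+1}Y_j;\Omega'')\|_{TV}\lessapprox M^\beta N^{-\beta-\varepsilon}\lessapprox M^{-\varepsilon}.\label{e.s1}
\end{equation}

\emph{Step 2.} Condition on $\mathcal G_j$ and work on $\Omega_j$. Put $c=F[\chi]+c_h-c_{h_j}$ and $y=P_jY_j$. Given $y$, the law of $\Delta Y_j$ is (\ref{e.cond}), with this $c$ and with $K$ as in Lemma \ref{l.inv}. Let $\xi=M^\beta(y-P_jc)$. Its conditional second moment is $\lessapprox M$, because $\dim E_j\lesssim M$. So $\|\xi\|_2\lessapprox M^{1/2}$ outside an event of conditional probability at most $M^{-\eta}$. Suppose that this bound holds.

We have $y=P_jF[\chi]+P_j(c_h-c_{h_j})+M^{-\beta}\xi$. The projection $P_j$ has norm $\lesssim j$ on $L^\infty$, and $\|\xi\|_\infty\lesssim M^{1/2}\|\xi\|_2$. Hence Eqs.~(\ref{e.tail}) and (\ref{e.h}) give
\[
\|y_2-\ln A\|_\infty\lessapprox M^{-\beta-1}+M^{-1}+M^{1-\beta}\lesssim M^{-1/2-\varepsilon}.
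\]
Let $\tilde R=R(y_2)$. Then $\|\tilde R^{\pm1}\|_{op}\lessapprox1$ and $\|\tilde R^{-1}-R^{-1}\|_{op}\lessapprox M^{-1/2-\varepsilon}$. By Lemma \ref{l.inv},
\[
\|\Delta(K^{-1}-\tilde R^{-1})\|_{op}+\|S_K^{-1}-S_{\tilde R}^{-1}\|_{op}\lessapprox M^{-1/2-\varepsilon}.
\]
Moreover $M^\beta\|\Pi(c-c_h)\|_2\lessapprox M^{-1}$ by Eq.~(\ref{e.tail}).

Now rescale by $M^\beta$ and compare the laws (\ref{e.cond}) for $(c,K)$ and for $(c_h,\tilde R)$. Their means differ by $\lessapprox M^{-1/2-\varepsilon}\|\xi\|_2+M^{-1}\lessapprox M^{-\varepsilon}$. Their covariances are $\gtrapprox1$. Since $\Delta$ has rank $4M$, the covariances differ by $\lessapprox M^{-\varepsilon}$ in Hilbert--Schmidt norm. By Lemma \ref{l.A}(1), the two laws are at distance $\lessapprox M^{-\varepsilon}$.

We take $\eta$ so small that this bound and the bound in Eq.~(\ref{e.s1}) are $\lesssim M^{-\eta}$. Integrating over $y$ and over $\Omega'$ gives
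\[
\|\Law(P_{j+1}Y_j;\Omega')-\Law(P_jY_j;\Omega')\Gamma_j^{c_h}\|_{TV}\lesssim M^{-\eta}.
\]
Combined with Eq.~(\ref{e.s1}), this proves the proposition.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{t.comp}]
Let $\mathcal S$ be the space of formal Fourier series with values in $\R^2$, that is, the projective limit of the $E_j$. For a finite measure $\pi$ on $E_j$, let $\pi\Gamma^c_{\geq j}$ be the measure on $\mathcal S$ obtained by applying $\Gamma_j^c,\Gamma^c_{j+1},\dots$ in turn. The map $\pi\mapsto\pi\Gamma^c_{\geq j}$ is a contraction in total variation.

Fix $i$, and for $j\geq i$ let
\[
\mu_j=\Law(P_jY_j;\Omega_i\cap\dots\cap\Omega_j)\,\Gamma^{c_h}_{\geq j}.
\]
By Proposition \ref{p.step}, $\sum_{j\geq i}\|\mu_{j+1}-\mu_j\|_{TV}\leq\delta_i+C2^{-\eta i}$. So $\mu_j$ converges in norm. For $j\geq l$, the image of $\mu_j$ under $P_l$ is $\Law(P_lY_j;\Omega_i\cap\dots\cap\Omega_j)$. Lemma \ref{l.flow}(2) therefore identifies the limit as $\Law(F[\varphi];\bigcap_{j\geq i}\Omega_j)$. With $\pi_i=\Law(P_iY_i;\Omega_i)$, we conclude that
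\begin{equation}
\|\Law(F[\varphi])-\pi_i\Gamma^{c_h}_{\geq i}\|_{TV}\leq2\delta_i+C2^{-\eta i}.\label{e.main}
\end{equation}

Next we remove the shift $c_h$. For $r>0$ let $\mathcal O_r=\{x\in\mathcal S:\sup_j\|P_jx\|_\infty\leq r\}$. Since $\|P_jx\|_\infty\lesssim\|x\|_{H^1}$, Lemma \ref{l.flow}(1) gives $\PP(F[\varphi]\notin\mathcal O_r)\leq C/r$. Let $\mu'$ be the chain started from $\pi_i$ which uses $\Gamma_j^{c_h}(y,\cdot)$ when $\|y\|_\infty\leq r$ and $\Gamma_j^0(y,\cdot)$ otherwise. It agrees with $\mu_i$ on $\mathcal O_r$ and has the same mass, so $\|\mu'-\mu_i\|_{TV}\leq2\mu_i(\mathcal O_r^c)$.

By Eq.~(\ref{e.cond}), with $\tilde R=R(y_2)$, the entropy of $\Gamma_j^c(y,\cdot)$ relative to $\Gamma_j^0(y,\cdot)$ is
\[
\tfrac12M^{2\beta}\|S_{\tilde R}^{-1/2}\Delta\tilde R^{-1}\Pi c\|_2^2\leq\tfrac12M^{2\beta}\la\tilde R^{-1}\Pi c,\Pi c\ra\lesssim e^{\|y_2\|_\infty}\|\Pi_jc\|_{H^\beta}^2.
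\]
The chain rule for entropy and Pinsker's inequality now give
\[
\|\mu'-\pi_i\Gamma^0_{\geq i}\|_{TV}\lesssim e^{r/2}\|c_h-P_{i-1}c_h\|_{H^\beta}.
\]
The right side tends to zero uniformly in $\cc$, because the $c_h$ lie in a compact subset of $H^\beta$. Use Eqs.~(\ref{e.good}) and (\ref{e.main}), and let $i\to\infty$ and then $r\to\infty$. We obtain
\begin{equation}
\lim_{i\to\infty}\ \sup_\cc\|\Law(F[\varphi])-\pi_i\Gamma^0_{\geq i}\|_{TV}=0.\label{e.fin}
\end{equation}

For fixed $i$, each $\pi_i$ is a mixture, of mass at most one, of Gaussian laws on $E_i$. Their means are bounded, and by Proposition \ref{p.cov} their covariances lie in a compact set of positive definite matrices, uniformly in $\cc$. Such Gaussian laws form a relatively compact set in total variation. The same is true of the convex hull of this set and $0$. Since $\Gamma^0_{\geq i}$ does not depend on $\cc$, Eq.~(\ref{e.fin}) shows that the laws of $F[\varphi]$ form a totally bounded set. Hence so do the laws of its first component, $f_{\varphi_T}$. Finally, $g\mapsto f_g$ is a continuous injection of Polish spaces. It is therefore a Borel isomorphism onto its image and preserves total variation distances.
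\end{proof}

\section{Applications\label{s.7}}

We now show that the endpoint of the flow determines $A_T$. For $u\in L^2(\T)$ and $l\in\mathbb Z$ let
\[
\mathcal Q_j^l(u)=\frac1M\sum_{M<n\leq2M}n^{2\beta}\,\hat u(n+l)\,\overline{\hat u(n)}.
\]

\begin{prop}\label{p.A}
Let $h\in G_0$, let $\varphi_t=g_th$, and let $u$ be any $H^\beta$--valued random variable. Then $\mathcal Q_j^l(f_{\varphi_T}+u)\to\widehat{A_T[\varphi]}(l)$ in probability as $j\to\infty$.
\end{prop}

\begin{proof}
Use the control $(T/2,a,\id,h)$ with $\tau=T/2$ and $a^\circ=a$. Let $L$ be the first component of $L^j$, and consider only the frequencies $M/2<|n|\leq3M$. On these, $M^\beta\|f_{\varphi_T}+u-L\|_2$ is bounded in probability, by Lemma \ref{l.flow}(2), Eq.~(\ref{e.tail}), and the fact that $u$ and $c_h$ are in $H^\beta$. On the same frequencies, $M^\beta\|L\|_2$ has conditional second moment $\lessapprox M$ on $\Omega_j$. So $\mathcal Q_j^l(f_{\varphi_T}+u)-\mathcal Q_j^l(L)\to0$ in probability.

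On $\Omega_j$, Proposition \ref{p.cov}(3) shows that the conditional mean of $\mathcal Q_j^l(L)$ differs from $\widehat{A_T[\chi]}(l)$ by $\lessapprox M^{-1}$. The quadratic form $\mathcal Q_j^l$ has rank $\lesssim M$ and norm $\lesssim M^{2\beta-1}$. By Proposition \ref{p.cov}(1), its conditional variance is therefore $\lessapprox M^{-1}$. Finally, $A_T[\chi]\to A_T[\varphi]$ uniformly, almost surely.
\end{proof}

Taking $h=\id$ and $u=0$, we see that there is a measurable map $\mathcal A$ on $G$ with $\mathcal A(g_T)=A_T[g]$ almost surely. Its Fourier coefficients are the limits of $\mathcal Q^l_j(f_g)$ in $\nu_T$--measure. Convergence in measure passes to absolutely continuous measures. So if $\nu_T\ll\nu_{T'}$, the two versions of $\mathcal A$ agree $\nu_T$--a.e. Define
\[
I(g):=\int_\T\mathcal A(g)^{1/\alpha}.
\]
By Minkowski's inequality, almost surely
\begin{equation}
\infty>I(g_T)=\int_\T\|g'_\cdot(x)\|_{L^\alpha[0,T]}\,dx\geq\Big\|\int_\T g_\cdot'(x)\,dx\Big\|_{L^\alpha[0,T]}=T^{1/\alpha}.\label{e.mink}
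\end{equation}

\begin{proof}[Proof of necessity in Theorem \ref{t.FH}]
By Eq.~(\ref{e.aa2}) we may assume $a=a'$. Suppose $\nu_T\ll\nu_{T+t}$ for some $t>0$. Repeated convolution with $\nu_t$ gives $\nu_T\ll\nu_{T+nt}$ for all $n$. By Eq.~(\ref{e.mink}), $I\geq(T+nt)^{1/\alpha}$ holds $\nu_T$--a.e.\ for all $n$. This is impossible, since $I$ is finite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.erg}]
Let $h\in G_0$. By Theorem \ref{t.CM}, the laws of $g_Th$ and $hg_T$ are equivalent to $\nu_T$. So Proposition \ref{p.A} gives $\mathcal A(g_Th)=(h')^\alpha\,\mathcal A(g_T)\circ h$. Also $f_{hg_T}=f_{g_T}+f_h\circ g_T$ with $f_h\circ g_T\in H^\beta$, and hence $\mathcal A(hg_T)=\mathcal A(g_T)$. In both cases $I$ is unchanged. For every $T'>T$ we have $\nu_{T'}\ll\nu_T$, so $\nu_T(I\geq T'^{1/\alpha})>0$ by Eq.~(\ref{e.mink}). Thus $I$ is not essentially bounded, and in particular it is not constant.
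\end{proof}

\appendix

\section{Distances between Gaussian measures}

The following estimates are standard. What matters above is that the constant does not depend on the dimension.

\begin{lem}\label{l.A}
Let $X_1,X_2$ be Gaussian vectors in a Euclidean space, with means $c_1,c_2$ and covariances $K_1,K_2$. Suppose $K_1\geq r^2I$ with $r>0$. Then, with an absolute constant $C$:
\begin{enumerate}
\item $\|\Law(X_1)-\Law(X_2)\|_{TV}\leq C\big(r^{-1}|c_1-c_2|+r^{-2}\|K_1-K_2\|_{HS}\big)$;
\item if $(X_1,X_2)$ is jointly Gaussian, then
\[
\|\Law(X_1)-\Law(X_2)\|_{TV}\leq Cr^{-1}\big(\E|X_1-X_2|^2\big)^{1/2}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Applying $K_1^{-1/2}$ to both vectors reduces both items to the case $K_1=I$ and $r=1$. For (1), let $\lambda_i$ be the eigenvalues of $K_2-I$. We may assume $\sum_i\lambda_i^2\leq1/4$, since otherwise the bound is trivial. The entropy of $\Law(X_2)$ relative to $\Law(X_1)$ is
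\[
\tfrac12|c_1-c_2|^2+\tfrac12\sum_i\big(\lambda_i-\ln(1+\lambda_i)\big)\leq|c_1-c_2|^2+\sum_i\lambda_i^2,
\]
and Pinsker's inequality applies.

For (2), let $Z=X_2-X_1$ and $\delta^2=\E|Z|^2$. We may assume $\delta\leq1$. The coordinates of $X_1-c_1$ are orthonormal in $L^2(\PP)$, so Bessel's inequality gives $\|\operatorname{Cov}(Z,X_1)\|_{HS}\leq\delta$. Also $\|\operatorname{Cov}(Z)\|_{HS}\leq\delta^2$. Thus $\|K_2-I\|_{HS}\leq3\delta$ and $|c_1-c_2|\leq\delta$, and item (1) applies.
\end{proof}

\end{document}
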